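\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\PP}{\mathcal{P}}

\title{A Polylogarithmic Approximation for Independent Set\\ of Segments and Convex Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For any fixed $\eps>0$, we give a deterministic polynomial time $O(\log^{1+\eps}m)$-approximation algorithm for the maximum weight independent set among $m$ $x$-monotone polygons. This covers line segments and convex polygons of arbitrary directions, sizes and complexity. The best published polynomial time ratio is $\OPT^{\eps}$, even for unweighted segments. If one vertical line meets all the polygons, our ratio improves to $O(\log^{\eps}m)$.

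We use recursive partitioning by cheap balanced cuts, as in the quasi-polynomial scheme of Adamaszek, Har-Peled and Wiese. Our cuts follow up to $\Theta(\log m/\log\log m)$ polygons, and yet every subproblem is described by only $O(\log m)$ bits. One ingredient is a separator theorem in which every object has one price for being crossed and another for being followed.
\end{abstract}

\section{Introduction}

In the \emph{Independent Set of Polygons} problem, the input consists of $m$ weighted polygons in the plane, encoded by $n$ bits, and one wants a heaviest subset of pairwise disjoint polygons. We consider \emph{$x$-monotone} polygons, that is, connected polygons that meet every vertical line in a (possibly empty) interval. Degenerate polygons are allowed, so segments, $x$-monotone paths and convex polygons all qualify. The polygons may be all closed or all open.

\paragraph{Quasi-polynomial time.}
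Adamaszek, Har-Peled and Wiese \cite{AHW} gave a $(1+\eps)$-approximation for arbitrary polygons in time $2^{\mathrm{poly}(\log m,1/\eps)}n^{O(1)}$, and took it as evidence that far better polynomial time ratios should exist. Chuzhoy and Ene \cite{CE} obtained a faster scheme for unweighted rectangles. Bonnet and Chang \cite{BC} obtained a quasi-polynomial scheme for much wider classes of graphs.

\paragraph{Fat objects and few directions.}
Polynomial time approximation schemes are known for fat objects \cite{EJS} and for unweighted pseudo-disks \cite{CH}. For axis-parallel rectangles there is an $O(\log\log m)$-approximation in the weighted case \cite{CW}. In the unweighted case Mitchell \cite{Mit} found a constant factor approximation, later improved to $2+\eps$ \cite{GKMMPW,GRR}. Grandoni et al.\ \cite{GHMT} extended this approach to a ratio of $8d/3$ for convex polygons whose edges have a constant number $d$ of directions.

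\paragraph{Arbitrary directions.}
Here much less is known, already for unweighted segments. Agarwal and Mustafa \cite{AM} achieved the ratio $m^{1/2+o(1)}$, and Fox and Pach \cite{FP} achieved $m^{\eps}$. Cslovjecsek, Pilipczuk and W\k{e}grzycki \cite{CPW} obtained $\OPT^{\eps}$, for arbitrary unweighted polygons.

\paragraph{The challenge.}
A balanced cut that follows $T$ polygons destroys about a $1/T$ fraction of the solution, and the recursion has $\Theta(\log m)$ levels. Naming a polygon takes $\log m$ bits. Thus polynomial time seems to force $T=O(1)$, and hence a polynomial loss, while a polylogarithmic loss calls for $T$ of order $\log m/\log\log m$.

\begin{figure}[t]
\centering
\begin{tabular}{|l|l|l|l|l|}
\hline
Shape & Weights & Ratio & Time & Reference\\ \hline\hline
Polygons & yes & $1+\eps$ & quasi-polynomial & \cite{AHW}\\ \hline
Segments & no & $m^{\eps}$ & polynomial & \cite{FP}\\ \hline
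Polygons & no & $\OPT^{\eps}$ & polynomial & \cite{CPW}\\ \hline\hline
$x$-monotone polygons & yes & $O(\log^{1+\eps}m)$ & polynomial & Theorem \ref{thm:main}\\ \hline
\quad meeting one vertical line & yes & $O(\log^{\eps}m)$ & polynomial & Theorem \ref{thm:main}\\ \hline
\end{tabular}
\caption{Earlier and new results for objects with arbitrary directions.}
\label{fig:results}
\end{figure}

\subsection{Our results}

We give an $O(\log^{1+\eps}m)$-approximation for weighted $x$-monotone polygons, with running time $m^{O(1/\eps)}+n^{O(1)}$; see Figure \ref{fig:results}. A factor $O(\log m)$ comes from the standard reduction to polygons that meet a common vertical line. For that case we achieve the ratio $O(\log^{\eps}m)$.

\subsection{Technical contribution}

\paragraph{Naming polygons cheaply.}
A cut need not follow a particular polygon of the optimal solution. Any input polygon squeezed between two of its close neighbors will do. Given a wider strip that is already known, naming such a substitute costs the logarithm of the ratio between the numbers of input polygons in the two strips. These costs telescope to $O(\log m)$ over the whole recursion. Describing a cut relative to a coarser subproblem is an idea of Chuzhoy and Ene \cite{CE}, who applied it to coordinates of rectangles. Choosing substitutes from a common sample is the familiar device of min-wise sampling \cite{Bro}.

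\paragraph{Cuts with two prices.}
The naming costs vary widely among the polygons. We prove that if crossing an object $q$ costs $w_q$ and following it costs $c_q$, then there is a balanced cut of cost $O(\sqrt{\sum w_qc_q}+\max c_q)$. An extra logarithmic factor here would ruin our bound. The proof adapts the Besicovitch inequality and filling arguments from metric geometry \cite{Gro,Pap}.

\paragraph{Forgetting the history.}
Each name refers to earlier strips, and a long and thin subproblem may depend on too many of them. We break such subproblems by random deletions. Planarity shows that a typical subproblem has few essentially different connected parts, which makes a union bound possible. The counting combines Clarkson--Shor sampling \cite{CS} with the known $K_5$ argument for bounding VC-dimension (see, e.g., \cite{BRR}).

\paragraph{Paper organization.}
Section \ref{sec:alg} describes the algorithm, assuming a structural lemma. Section \ref{sec:cut} proves the separator theorem. Section \ref{sec:part} uses it to partition the optimal solution, and Section \ref{sec:code} derives the structural lemma from this partition. We conclude in Section \ref{sec:concl}.

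\section{The approximation algorithm}\label{sec:alg}

\subsection{Stabbed instances}

\begin{defn}
A \emph{stabbed instance} is a set of objects, where each object $u$ has a positive integer \emph{length} $\ell^\sigma(u)$ on each \emph{side} $\sigma\in\{-,+\}$. The object is \emph{present} in the \emph{columns} $1,\dots,\ell^\sigma(u)$ of side $\sigma$. Each column carries a strict partial order $\prec$ on the objects present in it, and the two first columns carry the same order. Two objects $u,v$ are \emph{compatible} if $u\prec v$ in all their common columns, or $v\prec u$ in all of them. We seek a largest \emph{independent} (i.e., pairwise compatible) set.
\end{defn}

\begin{lemma}\label{lem:red}
The problem for $m$ weighted $x$-monotone polygons reduces in polynomial time, losing a factor $O(\log m)$, to stabbed instances with $m^{O(1)}$ objects and columns, in which the lengths on each side are distinct. If one vertical line meets all the polygons, the loss is a factor $2$.
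\end{lemma}

\begin{proof}
Choose $O(m^2)$ vertical lines so that every polygon meets one of them, and every intersecting pair has a common point on one of them. As in \cite{AKS}, store the lines in a balanced search tree, and assign each polygon to the highest node whose line it meets. Polygons at different nodes of the same depth are disjoint. We solve each node separately and keep the best depth. If one line meets all the polygons, we make it the root.

For a given node, the columns of a side are the chosen lines on that side, starting with the line of the node. Let $u\prec v$ if $u$ lies entirely below $v$ on the line. Disjoint polygons have the same order over their whole common $x$-range, and intersecting ones are incomparable in some column. So compatible means disjoint.

Scale the weights so that the largest is $2m$, and round them down. This loses at most half of the optimum. Replace a polygon of weight $w$ by $w$ copies that form the same chain in every column. Finally, if there are now $N$ objects, repeat each column $N$ times, and change each length $\ell$ of the $i$th object to $(\ell-1)N+i$. Compatibility is not affected.
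\end{proof}

From now on we consider one such instance, with optimum $\OPT$. Logarithms are binary. Let $K$ be a parameter, larger than a suitable absolute constant. Let $L\ge K$ be a power of two such that there are at most $2^L$ objects and all lengths lie in $\{1,\dots,2^L\}$. For fixed $K$ we have $L=O(\log m)$. Put
\[
\Lambda=\log L\qquad\text{and}\qquad \tau=KL\le L^2 .
\]
The \emph{dyadic intervals} arise from $\{1,\dots,2^L\}$ by repeated halving, and they form a binary tree. Except in Theorem \ref{thm:main}, constants hidden in $O(\cdot)$ are absolute.

\subsection{Short codes for subproblems}

For objects $u,v$ and $h\le\min(\ell^\sigma(u),\ell^\sigma(v))$, the \emph{strip} $S^\sigma(u,v,h)$ is the set of objects $z$ such that $\ell^\sigma(z)\ge h$, and $u\preceq z\preceq v$ in the columns $1,\dots,h$ of side $\sigma$.

\begin{lemma}\label{lem:rep}
In time $2^{O(L)}$ one can choose an object $\rep V\in V$ for every non-empty strip $V$, with the following property. If $V\subseteq S=S^\sigma(u,v,h)$, then $\rep V$ can be specified by $\log(|S|/|V|)+O(\Lambda)$ bits, given $u$ and $v$ but not $h$.
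\end{lemma}

\begin{proof}
There are $2^{O(L)}$ strips. For each $j\le L$, sample the objects with probability $\min(1,\Theta(L/2^j))$. By Chernoff's inequality, there is an outcome $Z_j$ with $1\le|S\cap Z_j|=O(L|S|/2^j)$ for all strips $S$ of size at least $2^j$. The method of conditional probabilities \cite{Rag} finds such an outcome. Let $\rep V$ be the first object of $V\cap Z_j$, where $j=\lfloor\log|V|\rfloor$.

To specify it, give $\sigma$, $j$ and $i=\lfloor\log|S|\rfloor$. The strips $S^\sigma(u,v,\cdot)$ are nested, so the largest of them with size below $2^{i+1}$ is a known superset $S'$ of $S$. It remains to give the rank of $\rep V$ in $S'\cap Z_j$, a set of size $O(L|S|/|V|)$.
\end{proof}

A \emph{wall} is a triple $(u,\sigma,h)$ with $h\le\ell^\sigma(u)$. It stands for the object $u$ in the columns $1,\dots,h$ of side $\sigma$, and $h$ is its \emph{length}.

\begin{defn}
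A \emph{code} is a bit string that lists the following items.
\begin{enumerate}[label=(\Alph*),nosep]
\item A subtree of the dyadic tree that contains the root, at two bits per node.
\item Further dyadic intervals, each given by the path to it from an earlier listed interval.
\item Objects, each given either explicitly or, as in Lemma \ref{lem:rep}, relative to two earlier ones.
\item For each side, a sequence of walls $w_1,\dots,w_s$ and \emph{bounds} $b_0,\dots,b_s$. The walls use listed objects, and every length and non-zero bound is the maximum of a listed interval.
\end{enumerate}
The code \emph{describes} the set of objects $u$ that have, on each side $\sigma$, a position $j$ such that $\ell^\sigma(u)\le b_j$, and $w_1,\dots,w_j\prec u\prec w_{j+1},\dots,w_s$ in all common columns.
\end{defn}

Our codes have $O(\tau)$ bits, so a pointer to an earlier item takes $O(\Lambda)$ bits. Any single object or number can be listed with $O(L)$ bits.

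\subsection{The dynamic program}

A \emph{separation tree} is a rooted tree of non-empty sets of objects. Each node has at most two children, every child is a subset of its parent, and every object of a node is compatible with every object of its sibling. Picking one object from each leaf gives an independent set. The rest of the paper proves the following.

\begin{lemma}[Structural lemma]\label{lem:struct}
There is a separation tree with $\Omega\bigl(\OPT/(KL^{O(1/K)})\bigr)$ leaves, in which every set has a code of $O(\tau)$ bits.
\end{lemma}

The algorithm decodes all the $2^{O(\tau)}=m^{O(K)}$ strings of this length, and processes the resulting non-empty sets by increasing size. For a set $Z$ it stores the largest of the following candidates: a single object of $Z$; the solution stored for a proper subset of $Z$; and the union of the solutions stored for two mutually compatible subsets of $Z$. By induction, it finds an independent set with at least as many objects as the tree has leaves. Taking $K=\Theta(1/\eps)$ and applying Lemma \ref{lem:red} gives our main result.

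\begin{theorem}\label{thm:main}
Fix $\eps\in(0,1]$. Given $m$ weighted $x$-monotone polygons encoded by $n$ bits, one can deterministically compute, in time $m^{O(1/\eps)}+n^{O(1)}$, an independent set whose weight is within a factor $O(\log^{1+\eps}m)$ of the optimum. If one vertical line meets all the polygons, the factor is $O(\log^{\eps}m)$.
\end{theorem}

\section{Balanced cuts with two prices}\label{sec:cut}

This section is independent of the others. We are given a sequence of \emph{bars} and a sequence of \emph{columns}, and each bar is present in a non-empty interval of columns. A bar $q$ has a \emph{weight} $w_q\ge0$ and a \emph{toll} $c_q>0$.

\begin{defn}
A \emph{cut} consists of disjoint sets $D$ and $Y$ of bars, and a coloring of the other bars with two colors. Whenever two bars of different colors are present in a column, some bar of $Y$ between them must be present in that column. The \emph{cost} of the cut is $\sum_{q\in D}w_q+\sum_{q\in Y}c_q$.
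\end{defn}

\begin{lemma}\label{lem:cut}
Let $A=\sum_qw_qc_q$ and $c_*=\max_qc_q$. For any assignment of non-negative masses to the bars, there is a cut of cost $O(\sqrt A+c_*)$ in which each color has at most $4/5$ of the total mass.
\end{lemma}

A bar can always be moved from $D$ to $Y$, so we may assume that $w_q\le c_q$.

\subsection{A graph on the sphere}

Remove the empty columns, and replace every other column by two adjacent copies. Draw the columns as the vertical lines $x=1,\dots,M$. If the $q$th bar occupies the columns $a,\dots,a'$, draw it from $(a,q)$ to $(a',q)$, and draw its \emph{rail} from $(a-1,q+\frac12)$ to $(a'+1,q+\frac12)$. Enclose the bars and rails in a tall rectangle whose vertical sides are $x=0$ and $x=M+1$.

The rectangle, the columns and the rails (but not the bars) form a plane graph. A vertical edge meets at most one bar, and is then a \emph{crossing edge} of that bar. Contract the boundary of the rectangle and all the vertical edges that meet no bar. The result is a graph $G$ on the sphere. The \emph{edges of $q$} are its rail edges and crossing edges, and $U_q$ is the set of their endpoints.

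Every face lies between two consecutive vertical lines and has at most four edges. If its top lies on the rail of $q$, then its vertical edges are crossing edges of $q$, and all its vertices are in $U_q$. Every other face has a single vertex.

The \emph{cost} of an edge set is a sum over the bars. The bar $q$ contributes $c_q$ if the set contains a rail edge of $q$, and otherwise it contributes $w_q$ if the set contains a crossing edge of $q$. Thus every bar is paid for at most once. Let $d(p,p')$ be the minimum cost of a walk from $p$ to $p'$. This is a pseudometric, and $U_q$ has diameter at most $c_q$.

\subsection{An area inequality}

We consider maps $f$ from the vertices of $G$ to the plane, extended linearly along the edges. Distances in the plane are in the maximum norm, and squares are open and axis-parallel. A closed walk $\gamma$ \emph{surrounds} a square $Q$ if $f(\gamma)$ misses $Q$ and has a non-zero winding number around it. Fix a vertex $p_q\in U_q$, and let $\Box_q$ be the square of side $4c_q$ centered at $f(p_q)$.

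\begin{lemma}\label{lem:area}
Let $\gamma$ surround a square $Q$ of side at least $s>0$. Suppose that the bars are partitioned into \emph{live}, \emph{collapsed} and \emph{remote} ones, such that:
\begin{enumerate}[label=(\roman*),nosep]
\item every live bar has toll at most $s$;
\item if a walk from $p$ to $p'$ uses only edges of live bars and crossing edges of collapsed bars, then $\|f(p)-f(p')\|$ is at most the cost of its edges that belong to live bars;
\item for every remote bar $q$, the convex hull of $f(U_q)$ misses $Q$.
\end{enumerate}
Then $\area(Q)\le16\sum_{q\text{ live}}(w_q/c_q)\area(Q\cap\Box_q)$.
\end{lemma}

\begin{proof}
We use induction on the number of halvings that bring $s$ below all the tolls. If no bar is live, then the vertices of any face either have at most two distinct images, or their images have a convex hull that misses $Q$. So no face boundary winds around a generic point of $Q$. As $\gamma$ is an integer combination of face boundaries, this case cannot occur.

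In general, tile $Q$ by equal squares of side $s'\in[s,2s)$. It suffices to prove the inequality for one tile $Q'$. Let $H$ be the set of live bars $q$ such that $c_q>s/2$ and the convex hull of $f(U_q)$ meets $Q'$. Let $\omega$ be their total weight. For $q\in H$, the square $\Box_q$ contains a square of side $2c_q$ centered at a point of $Q'$, and so $\area(Q'\cap\Box_q)\ge c_q^2$. Since $c_q\ge s'/4$, the bars of $H$ contribute at least $4\omega s'$ to the right-hand side. If $\omega\ge s'/4$, we are done.

Otherwise, declare the bars of $H$ collapsed, and the other live bars of toll above $s/2$ remote. Let $d'(p,p')$ be the least cost, in the sense of (ii), of a walk that is allowed by the new partition. Define, for both coordinates $i$,
\[
f'_i(p)=\min_{p'}\bigl(f_i(p')+d'(p,p')\bigr).
\]
Then $f'$ satisfies (ii) for the new partition. An allowed walk was allowed before too, at a cost larger by at most $\omega$. Hence $f_i-\omega\le f_i'\le f_i$.

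Obtain $Q''$ by moving every side of $Q'$ inward by $\omega$. Its side exceeds $s/2$, and $\area(Q')-\area(Q'')\le4\omega s'$. No point moves by more than $\omega$ when $f$ is replaced by $f'$. Therefore $\gamma$ surrounds $Q''$ under $f'$, condition (iii) holds for $f'$ and $Q''$, and the overlap of $Q''$ with the new $\Box_q$ is at most the overlap of $Q'$ with the old one. Apply the induction hypothesis to $f'$, $Q''$ and $s/2$.
\end{proof}

The pseudometric $d$ need not have geodesics, so we modify it. Put $R=6c_*$. Let $\rho(p,p')$ be the minimum of $\sum_i d(p_i,p_{i+1})$ over all sequences from $p$ to $p'$ in which every term is at most $R$. Then $\rho\ge d$, with equality whenever $d\le R$.

\begin{lemma}\label{lem:square}
If $f$ is $1$-Lipschitz for $\rho$, and a closed walk surrounds a square $Q$ of side at least $c_*$, then $\area(Q)\le256A$.
\end{lemma}

\begin{proof}
Tile $Q$ by squares of side in $[c_*,2c_*)$. For a tile $Q'$, clamp both coordinates of $f$ to the ranges of $Q'$, extended by $2c_*$ at each end. The clamped map has an image of diameter at most $R$, so it is $1$-Lipschitz for $d$. Edges have images of length at most $c_*$, so the edges that move stay away from $Q'$, and the walk still surrounds $Q'$. If $f(p_q)$ moves, then the new $\Box_q$ misses $Q'$. Thus Lemma \ref{lem:area}, with all bars live, bounds $\area(Q')$ in terms of the original squares $\Box_q$. Sum over the tiles, and use $\area(\Box_q)=16c_q^2$.
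\end{proof}

\subsection{Finding the cut}

Fix a vertex $o$, and group the vertices $p$ into \emph{bands} by the value of $\lfloor\rho(o,p)/c_*\rfloor$. Join two vertices of the same band if they lie on a common face, and call the resulting components \emph{clusters}. The vertices of a face belong to at most two clusters.

\begin{lemma}\label{lem:cluster}
Every cluster has $\rho$-diameter $O(\sqrt A+c_*)$.
\end{lemma}

\begin{proof}
Let $p$ and $p'$ lie in one cluster, and assume that $\Delta=\rho(p,p')\ge10R$. Consider the $1$-Lipschitz map $f=(f_1,f_2)$, where $f_1(z)=\rho(o,p)-\rho(o,z)$ and $f_2(z)=\rho(p,z)$.

Any two vertices $a,a'$ are joined by a walk whose vertices $z$ satisfy $\rho(a,z)+\rho(z,a')\le\rho(a,a')+2R$: connect the members of an optimal sequence by walks of cost at most $R$. Such a walk from $o$ to $p$ is mapped into the half-plane $f_2\le f_1+2R$. Such a walk from $p'$ to $o$ has $\rho(z,p')\le f_1(z)+3R$, so it is mapped into $f_1+f_2\ge\Delta-3R$. Finally, a walk from $p$ to $p'$ along the faces that link the cluster is mapped into $f_1\le R$.

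The complement of the three half-planes is a triangle, which contains a square of side $\Delta/10$. By the convexity of the half-planes, the concatenation of the three walks can be deformed outside this triangle to its boundary. So it surrounds the square, and Lemma \ref{lem:square} gives $\Delta=O(\sqrt A)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cut}]
Let the total mass be $1$. If some bar has mass at least $1/5$, let it form $Y$ alone, and give all the other bars the same color. Otherwise, put the mass of each bar on a face that contains a piece of it. Every face then has mass below $1/5$.

We work with sets of edges and of faces modulo two. Choose a center in every cluster. Fix a cheapest path from each vertex to its center, and one between each pair of centers. For an edge $e=pp'$, let $z_e$ be the sum of $e$, the paths from $p$ and $p'$ to their centers, and the path between these centers. By Lemma \ref{lem:cluster}, $z_e$ has cost $O(\sqrt A+c_*)$. It is a cycle modulo two, so it is the boundary of two complementary sets of faces, its \emph{sides}.

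Assume that every $z_e$ has a side $X_e$ of mass below $1/5$. Around a face $F$ there are at most two centers, so all the paths cancel, and $\sum_{e\in\partial F}z_e=\partial F$. Hence $F+\sum_{e\in\partial F}X_e$ has no boundary. It is a sum of at most five sets, so its mass is below $1$, and it is therefore empty. Now sum over all the faces. Every $X_e$ appears twice, and we find that the set of all faces is empty, which is absurd.

So both sides of some $z_e$ have mass at most $4/5$. Let $Y$ be the set of bars with a rail edge in $z_e$, and let $D$ be the set of the other bars with an edge in $z_e$. Every remaining bar lies on one side, which determines its color. Suppose that two bars of different colors share an original column. Between the two copies of this column, a vertical segment from one bar to the other must meet $z_e$. It does so on the rail of a bar of $Y$ that lies between them and is present in that column.
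\end{proof}

\section{Partitioning the optimal solution}\label{sec:part}

We return to the stabbed instance. Fix an independent set whose size $k\ge\OPT/2$ is a power of two. Its objects are ordered in the same way in all the columns. We call them \emph{rows}, and number them in this order. The constructions in the rest of the paper serve only for the analysis. Put
\[
B=L^{40}\qquad\text{and}\qquad r=(40\ln L)/\tau .
\]

\subsection{Windows, buckets and frames}

Let $E$ be the largest integer with $k/B^E\ge B$, and note that $E\Lambda\le L$. For $0\le i\le E$, split the rows into $B^i$ intervals of equal size, the \emph{windows} of level $i$. The windows form a tree. The following definitions are made for each side $\sigma$, which we omit when it is clear.

The \emph{buckets} of a window $W$ partition $\{1,\dots,2^L\}$ into dyadic intervals. Start with the buckets of the parent of $W$ (at the root, with a single interval). As long as some bucket contains the lengths of more than $|W|/L^3$ rows of $W$, halve it. This takes at most $L^4$ halvings, so every window has at most $L^5$ buckets.

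For an interval $W$ of rows, let $V(W,h)$ be the strip $S(q,q',h)$, where $q$ and $q'$ are the first and last rows of $W$ of length at least $h$. If there is no such row, it is empty. This set can only shrink when $W$ shrinks or $h$ grows. For a row $q$, let $W_i(q)$ be its window of level $i$, and let $I_i(q)$ be the bucket of that window that contains its length. Put
\[
V_i(q)=V\bigl(W_i(q),\min I_i(q)\bigr)\qquad\text{and}\qquad
\phi_i(q)=\log|V_i(q)|+\log|I_i(q)| .
\]
Both summands are non-increasing in $i$, and $0\le\phi_i(q)\le2L$.

A \emph{class} of level $i<E$ is a triple $(W,\sigma,I)$, where $W$ is a window of level $i+1$ and $I$ is a bucket of its parent $W^{\uparrow}$. Its \emph{members} are the rows of $W$ with length in $I$. For $i\ge1$, they all belong to one \emph{parent class} of level $i-1$.

Consider a class that has members, and let $h=\min I$. The class is \emph{regular} if $W$ has a sibling $W'$ before it and a sibling $W''$ after it, such that $V(W',h)$, $V(W,h)$ and $V(W'',h)$ are non-empty and have the same value of $\lfloor\log|\cdot|\rfloor$. Fix such siblings. The \emph{frame} of the class is the triple $\bigl(\rep V(W',h),\,\rep V(W'',h),\,I\bigr)$. Transitivity in each column shows that this frame $(u,v,I)$ satisfies
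\begin{equation}\label{eq:sand}
V(W,h')\subseteq S(u,v,h')\subseteq V(W^{\uparrow},h')\qquad\text{for all }h'\le\min I .
\end{equation}
A row is \emph{regular} if all its classes are. For a given $W^{\uparrow}$, side and bucket, at most $2(L+1)$ of the $B$ children give an irregular class. So only $O(L^7k/B)$ rows are irregular.

The \emph{price} of a class of level $0$ is $L$. The price of a class $(W,\sigma,I)$ of level $i\ge1$ with a member $q$ is
\[
\Lambda+\phi_{i-1}(q)-\log|V(W,\min I)|-\log|I| ,
\]
which does not depend on the choice of $q$.

\begin{lemma}\label{lem:frame}
(A) The classes of a row have total price at most $12L$. (B) A frame of a class of price $\pi$ can be listed with $O(\pi)$ bits, provided that the frame of the parent class, if any, is already listed.
\end{lemma}

\begin{proof}
For $i\ge1$ the price is at most $\Lambda+\phi_{i-1}(q)-\phi_{i+1}(q)$, which gives (A). For (B), level $0$ is trivial. Otherwise, let $(u,v,I^{\uparrow})$ be the frame of the parent class. By \eqref{eq:sand}, the strip $S(u,v,\min I^{\uparrow})$ contains $V(W',h)$ and $V(W'',h)$, and is contained in $V_{i-1}(q)$. The former two sets have size at least $|V(W,h)|/2$. List their representatives using Lemma \ref{lem:rep}, and list $I$ by its path from $I^{\uparrow}$.
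\end{proof}

\subsection{Regions and their walls}

Starting with the regular rows, we gradually create walls and delete rows. The rows that are not yet deleted are the \emph{survivors}. Each wall $(u,\sigma,h)$ is placed at a row $p$ with $\ell^\sigma(p)\ge h$, its \emph{sponsor}. It has a \emph{block}, an interval $W\ni p$ of rows with $u\in V(W,h)$, and all of $W$ is deleted when the wall is created. The blocks of the walls of a side will be disjoint. Hence, in every column, the walls and survivors present are ordered by $\prec$ in the order of their rows.

The walls present in a column split the other rows into \emph{gaps}. We imagine two more walls of length $2^L$, before and after all the rows. The gaps that are bounded by the same two walls occupy an interval of columns, and form a \emph{cell}. A survivor \emph{visits} a cell if it lies in a gap of that cell, in a column where it is present. In that case it is also present in the first column of the cell.

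The survivors are partitioned into \emph{regions}, some of which may be empty. The \emph{cells of a region} are those that its rows visit, and the \emph{walls of a region} are the real walls that bound its cells. We maintain three invariants.
\begin{enumerate}[label=(I\arabic*),nosep]
\item Distinct regions have no common cell.
\item A region assigns to each of its walls a \emph{price} in $[\Lambda,L]$, and these sum to at most $\tau$.
\item Every region has a \emph{nominal size}, which is at least its number of rows. The nominal sizes sum to $k$, and are within a factor $4$ of each other.
\end{enumerate}
Each survivor $q$ also has a \emph{weight} $\mu(q)$, initially $1$. We shall see that the weights never exceed a number $\mu_*=L^{O(1/K)}$, and $1\le\mu_*\le L$ since $K$ is large.

At time $t=1$ there is one region and no wall. At time $t$ there are $t$ regions, and we split one of largest nominal size into two. We stop at time $\lceil k/(10K\mu_*)\rceil$.

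The \emph{era} of time $t$ is $e=\lfloor\log_Bt\rfloor\le E+1$. The blocks of era $e$ are the windows of level $e+2$ if $e\le E-2$, and are the single rows otherwise. Blocks only get finer with time. So a current block that has a survivor contains no wall, and by (I1) all its survivors belong to one region. An era is \emph{main} if $3\le e\le E-2$. At most six eras are not main.

\subsection{Splitting a region}

Let $R$ be the region to be split, in era $e$. If it is empty, we just halve its nominal size. Otherwise we perform the following steps.

\paragraph{Step 1: Tickets.}
This step takes place only in main eras. Its purpose is to pay for the binary digits of the lengths of the walls.

A \emph{ticket} is a triple $(W,\sigma,J)$, where $W$ is a window and $J$ is a dyadic interval. It \emph{covers} the rows $q\in W$ with $\ell^\sigma(q)\ge\min J$. Consider a current block $W$ that meets $R$, and a side $\sigma$. An interval $J$ is \emph{thick} if the survivors of $W$ with length in $J$ have positive total weight, and this weight is at least that of the survivors of $W$ with length above $\max J$. Every dyadic interval that contains a thick one is thick.

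As long as some thick $J$ has no ticket $(W',\sigma,J)$ with $W'\supseteq W$, take a longest such $J$ and issue the ticket $(W,\sigma,J)$. Multiply the weight of each covered survivor by $\exp(r)$ if its length is in $J$, and by $\exp(-r)$ otherwise. This does not decrease the total weight. Moreover, whenever a ticket $(W,\sigma,J)$ exists, every dyadic $J'\supseteq J$ has a ticket $(W',\sigma,J')$ with $W'\supseteq W$.

\paragraph{Step 2: Proposed walls.}
For $p\in R$ and a side $\sigma$, in a main era, let
\[
\delta^\sigma(p)=\Lambda+\phi_{e-3}(p)-\phi_{e+2}(p)+\#\bigl\{\text{tickets }(W,\sigma,J): p\in W,\ \ell^\sigma(p)\in J,\ \mathrm{level}(W)\ge e-1\bigr\}.
\]
In the other eras let $\delta^\sigma(p)=L$.

In a main era, $p\in R$ \emph{can sponsor} $q\in R$ on side $\sigma$ if they lie in the same block, the length of $p$ is in a higher bucket of this block than the length of $q$, and the smallest dyadic interval $J$ containing both lengths is thick. Among these rows $p$, take one that minimizes $\delta^\sigma(p)$. If $\delta^\sigma(p)<L$, we propose for $q$ the wall
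\[
\bigl(\rep V_{e+2}(p),\,\sigma,\,h\bigr),\qquad\text{where $h$ is the maximum of the lower half of $J$,}
\]
with sponsor $p$ and price $\beta^\sigma(q)=\delta^\sigma(p)$. The bucket $I_{e+2}(p)$ lies in the upper half of $J$, so $\ell^\sigma(q)\le h<\min I_{e+2}(p)$. In all other cases, and in all other eras, we propose the wall $(q,\sigma,\ell^\sigma(q))$, with sponsor $q$ and price $\beta^\sigma(q)=L$.

Put $\delta=\delta^-+\delta^+$, $\beta=\beta^-+\beta^+$ and $\Psi=\sum_{q\in R}\mu(q)\beta(q)$.

\paragraph{Step 3: Cuts.}
Let $\lambda=\alpha\Psi/\tau^2$, where $\alpha$ is a large absolute constant. Put the columns of the two sides in one sequence, with the two first columns adjacent. Regard the rows and the walls of $R$ as bars. A row $q$ has weight $\mu(q)$ and toll $\lambda\beta(q)$. A wall of price $\pi$ has both weight and toll $\lambda\pi$. By (I2) we have $A\le\lambda\Psi+\lambda^2L\tau$ and $c_*\le2\lambda L$. So the cuts of Lemma \ref{lem:cut} have cost
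\[
O\bigl(\lambda\tau/\sqrt\alpha+\lambda\tau/\sqrt K\bigr).
\]

We balance two measures, the number of rows and the total price of the walls. Initially all the bars form one part. While some part has more than $1/8$ of either measure, apply Lemma \ref{lem:cut} to all the bars, with that measure restricted to the part as the mass. Split the part by color, and remove the bars of $D\cup Y$ from all the parts. This ends after $O(1)$ cuts. If $\alpha$ and $K$ are large, their total cost is at most $\lambda\tau/100$.

Next, merge the parts into two groups, each with at most $3/4$ of either measure. To do so, take a basic solution of the two equations for a fractional bisection, and round its at most two fractional parts.

\paragraph{Step 4: The new regions.}
For every row $q$ that lies in the set $Y$ of some cut, create its two proposed walls and delete its block. If several new walls have the same block and side, keep only a longest one. Also delete the rows that lie in the set $D$ of some cut, and the rows of $R$ that are covered by more than $\tau$ tickets.

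The remaining rows of the two groups form the two new regions. Give them between $1/4$ and $3/4$ of the nominal size of $R$ each, in accordance with (I3). In a new region, the price of a wall is $5/4$ times its price in $R$ (or its proposed price), capped at $L$. Finally, multiply the weight of each remaining row $q$ by $1+4\alpha\delta(q)/\tau$.

\subsection{Analyzing the partition}

\begin{lemma}\label{lem:inv}
(A) The invariants are maintained, and the cells of the new regions lie inside the cells of $R$. (B) In each era, a row takes part in $O(\Lambda)$ splits. (C) In an era $e\ge1$, a wall of price below $L$ was created by a split at time $B^{e-1}$ or later.
\end{lemma}

\begin{proof}
(A) A new wall lies along its sponsor, hence inside the cells of $R$, so the other regions are unaffected. Consider a cell of a new region. If both its walls are old, it lies in the old cell with the same walls, which a row of $R$ visits. If one of its walls is new, it lies in old cells that the sponsor of this wall visits. It follows also that the old walls of a new region are walls of $R$.

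Suppose that two remaining bars of different groups are present in a column. Then some bar of some $Y$ is present between them. This bar is an old wall, or it was replaced by a wall that is at least as long and lies in the same deleted block. So the two bars are separated by a wall in that column. This proves (I1). It also shows that a wall of one group is not a wall of the other group's region. The new walls and the old walls in neither group have total price at most $\tau/100$. Thus the total price in a new region is at most $\frac54(\frac34+\frac1{100})\tau\le\tau$. As we always split a region of largest nominal size, (I3) holds too.

(B), (C) At time $t$ the nominal sizes lie in $[k/(4t),4k/t]$, and a split reduces the nominal size by a factor between $4/3$ and $4$. This gives (B). It also shows that a region of era $e$ arose from a region at time $B^{e-1}$ by at least $\log_4(B/16)>\log_{5/4}L$ splits, which gives (C).
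\end{proof}

\begin{lemma}\label{lem:weight}
Let $\nu(q)$ be the number of tickets that cover the survivor $q$. For some $\mu_*=L^{O(1/K)}$, we always have $\mu(q)\le\mu_*\exp(-r\nu(q))$. At the end, the survivors have total weight at least $k/2$.
\end{lemma}

\begin{proof}
On each side, the length of $q$ lies in $L+1$ dyadic intervals, and each of them gets at most one ticket whose window contains $q$. Each such ticket is counted by $\delta(q)$ in at most four eras, and the differences of $\phi$ telescope. By Lemma \ref{lem:inv}(B), the sum of $\delta(q)$ over all the splits is $O(\Lambda L)$. Therefore
\[
\mu(q)\exp(r\nu(q))\le\exp\bigl(4r(L+1)+O(\Lambda L/\tau)\bigr)=L^{O(1/K)} .
\]

Next we bound $\Psi$ in a main era. Fix a block $W$ and a side $\sigma$. Lay out the survivors of $W$ along the real axis from $0$, by decreasing length, each as an interval as long as its weight. A bucket occupies at most $\eta=\mu_*|W|/L^3$ of the axis. Let $q$ be the row at a point $z>2\eta$, and let $p$ be the row at $z/2$. Then $p$ lies in a higher bucket than $q$. A dyadic interval that contains both lengths has weight at least $z/2$ inside it and at most $z/2$ above it, so it is thick. Hence $p$ can sponsor $q$, and $\beta^\sigma(q)\le\delta^\sigma(p)$. Integrating over $z$ and summing, we get
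\[
\Psi\le2\sum_{q\in R}\mu(q)\delta(q)+\frac{4\mu_*}{L^2}\sum_{W\text{ meets }R}|W| .
\]
In the other eras $\beta=\delta$, and the last term is not needed.

Imagine that the multiplication in Step 4 precedes the deletions. It gains $(4\alpha/\tau)\sum_{q\in R}\mu(q)\delta(q)$. As $\delta\le8L$ and $K$ is large, it at most doubles any weight. Deleting the rows of the sets $D$ then loses at most $2\lambda\tau=2\alpha\Psi/\tau$. So the net loss is at most $\mu_*\sum_W|W|/L^3$. Every block takes part in $O(\Lambda)$ splits, so over all the eras these losses add up to $O(\mu_*k/L^2)=O(k/L)$.

Three more kinds of deletions remain. An era $e\le E-2$ has at most $B^{e+1}$ splits, each of which deletes at most $\tau$ blocks of $k/B^{e+2}$ rows. Their total weight is $O(L^4k/B)$. In a later era a split deletes at most $K$ blocks, which are single rows, so by the choice of the stopping time their total weight is at most $k/10$. Finally, a row covered by more than $\tau$ tickets has weight at most $\mu_*L^{-40}$. The initial weight is $k-O(L^7k/B)$, and the lemma follows.
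\end{proof}

\section{Short codes for the partition}\label{sec:code}

The price of a wall pays only for the last few levels of its description. We now delete more rows, so that each connected part of what remains depends on only $O(\tau)$ older bits.

\subsection{Rays and tame regions}

Let $q$ be a row of a region $R$. Its \emph{limit} on side $\sigma$ is the largest $h$ such that the gaps containing row $q$ in the columns $1,\dots,h$ all belong to cells of $R$. The limit is at least $\ell^\sigma(q)$, and it is the length of a wall that bounds the last of these gaps. By Lemma \ref{lem:inv}(A), it never increases.

A \emph{ray} of $R$ is a triple $(q,\sigma,h)$, where $q\in R$ and $1\le h\le$ the limit. It lies in the gaps of row $q$ in the columns $1,\dots,h$. Two rays \emph{touch} if they have the same row or lie in a common gap. This relation defines \emph{connected} sets of rays. Rays of different regions do not touch.

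Fix an era $e\ge3$. Its \emph{hosts} are the regions at time $B^{e-1}$, with the gaps and rays they have at that time. Its \emph{atoms} are the windows of level $e-2$. A connected set of rays at any later time is also a connected set of rays of a host.

A ray $(q,\sigma,h)$ \emph{reaches} a class $(W,\sigma,I)$ of level $e-3$ if $q$ lies in the atom $W$ and $h\ge\min I$. The \emph{type} of a connected set of rays is the set of classes that its rays reach. A host is \emph{tame} if it meets at most $\tau+1$ atoms, and the types of its connected sets shatter no set of five classes. The rays of a host that meets at most $\tau+1$ atoms reach at most $N=4L^7$ classes. By Sauer's lemma \cite{Sau}, a tame host has $O(N^4)$ types.

\begin{lemma}\label{lem:tame}
The hosts of era $e$ that are not tame have $O(k/L^7)$ rows in total.
\end{lemma}

\begin{proof}
A host has at most $\tau$ walls, so its rows lie in at most $\tau+1$ gaps of the first column of side $+$. If it meets more atoms than that, then one of these gaps contains a boundary between two atoms. This happens for fewer than $B^{e-2}$ hosts.

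Suppose that $X$ of the other hosts shatter five classes, and fix five such classes for each of them. There are $M\le2L^5B^{e-2}$ classes of level $e-3$. Sample each with probability $1/N$. Call one of the $X$ hosts \emph{selected} if its five classes are sampled, and no other class that its rays reach is sampled. This happens with probability $\Omega(N^{-5})$.

Draw a ray $(q,\sigma,h)$ as the segment from $(0,q)$ to $(\sigma h,q)$. Join rays that share a gap of column $x$ by a vertical segment at abscissa $\sigma(x-\frac12)$. The drawings of different hosts are disjoint. Draw a class $(W,\sigma,I)$ as a vertical segment across the rows of $W$, at abscissa $\sigma\min I$. These segments are disjoint, and the drawing of a connected set of rays meets exactly the segments of its type.

We build a plane graph whose vertices are the sampled segments, by treating the selected hosts one at a time. As $K_5$ is not planar, two of the five classes of the current host are not yet adjacent. The host has a connected set that reaches these two and no other sampled class, so we can draw a new edge between them inside its drawing. Hence the number of selected hosts is at most three times the number of sampled classes. Taking expectations, we get $X=O(MN^4)=O(L^{33}B^{e-2})$. Each host has at most $4k/B^{e-1}$ rows, and the lemma follows.
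\end{proof}

\subsection{Random deletions}

The whole partition of Section \ref{sec:part} is now fixed. Independently, \emph{mark} each ticket with probability $1-\exp(-r)$, and each class of price $\pi$ with probability $1-\exp(-r\pi)$. A final survivor is \emph{clean} if it belongs to no marked class and is covered by no marked ticket.

Consider an era $e\ge3$. A ticket is \emph{old} if its window has level at most $e-2$. The \emph{context} of a class $(W,\sigma,I)$ of level $e-3$ consists of this class, its parent class, and so on down to level $0$, together with the old tickets $(W',\sigma,J)$ that have $W'\supseteq W$ and $\min J\le\min I$. If the class has a clean member, then nothing in its context is marked.

The \emph{top classes} of a type are obtained by keeping, for each atom and side, its class with the highest bucket. The context of a type is the union of the contexts of its top classes. The price of a context is the total price of its classes plus the number of its tickets. A tame host is \emph{good} if every one of its types whose top classes all have clean members has a context of price at most $\tau$.

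\begin{lemma}\label{lem:marks}
For some outcome of the marking, there is a set $C^*$ of $\Omega(k/L^{O(1/K)})$ clean rows whose hosts, in all eras $e\ge3$, are tame and good.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:frame}(A) and \ref{lem:weight}, a final survivor $q$ is clean with probability at least
\[
\exp\bigl(-12rL-r\nu(q)\bigr)\ge\mu(q)/L^{O(1/K)} .
\]
So the expected number of clean rows is at least $k/(2L^{O(1/K)})$, which exceeds $k/L$.

The types of a host do not depend on the marks. A context of price above $\tau$ is unmarked with probability at most $\exp(-r\tau)=L^{-40}$. So a tame host fails to be good with probability $O(N^4L^{-40})=O(L^{-12})$. By this and Lemma \ref{lem:tame}, summed over the eras, we exclude only $O(k/L^6)$ rows in expectation.
\end{proof}

\subsection{The separation tree}

A \emph{piece} is a non-empty set $C\subseteq C^*$ together with two rays for each $q\in C$, one on each side $\sigma$, of length at least $\ell^\sigma(q)$. Let $\PP(C)$ be the set of objects $u$ with the following property. On each side $\sigma$ there is a ray $(q,\sigma,h)$ of the piece such that $\ell^\sigma(u)\le h$ and, in all common columns, $u$ follows the current walls before row $q$ and precedes those after it. We need three facts.
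\begin{enumerate}[label=(P\arabic*)]
\item We have $C\subseteq\PP(C)$. Adding walls, shortening rays and removing rows can only shrink $\PP(C)$.
\item If no ray of $C$ touches a ray of $C'$, then any $u\in\PP(C)$ and $u'\in\PP(C')$ are compatible. Indeed, in every common column a wall lies between the two corresponding rays, and hence between $u$ and $u'$. The order of $u$ and $u'$ is the same throughout a side, and the two sides agree in their first columns.
\item In the definition of $\PP(C)$ it suffices to use the walls that bound a gap of some ray of $C$. The other comparisons follow by transitivity. So $\PP(C)$ is described by these walls, where the bound of a position is the greatest length of a ray that starts there.
\end{enumerate}

In an era $e\ge3$, we \emph{trim} a piece at an atom $W$ and a side $\sigma$ as follows. Among the classes $(W,\sigma,I)$ that have a member in the piece, take the one with the highest bucket. Then shorten all the rays of the piece in $W$ on side $\sigma$ to length at most $\max I$, the \emph{value} of the trim. A piece is \emph{stable} if it is connected and, in case $e\ge3$, no trim changes it. Every top class of the type of a stable piece has a member in $C^*$.

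At time $1$ there is a single stable piece, namely $C^*$ with rays of length $2^L$. To pass from time $t$ to time $t+1$, we add the new walls and shorten the rays that exceed their new limits. Then we apply the following operations, for the era of time $t+1$, until all the pieces are stable. A disconnected piece is split into one of its components and the rest. A connected piece that is not stable is trimmed at one atom and side.

By (P1) and (P2), the sets $\PP(\cdot)$ of all the pieces that ever occur form a separation tree. A final piece lies in one final region, which has $O(K\mu_*)$ rows by (I3). By Lemma \ref{lem:marks}, the tree has $\Omega\bigl(k/(KL^{O(1/K)})\bigr)$ leaves. The next lemma therefore completes the proof of Lemma \ref{lem:struct}.

\begin{lemma}
For every piece $C'$ that occurs, $\PP(C')$ has a code of $O(\tau)$ bits.
\end{lemma}

\begin{proof}
The initial piece is trivial. So let $C'$ arise from a stable piece $C$ during the passage from time $t$ to time $t+1$, and let $e$ be the era of time $t$. By (P3), we have to list certain walls and bounds. Each of these walls is a wall of the region of $C$, or was created when this region was split. So their total price is at most $2\tau$. Every price is at least $\Lambda$, so all the pointers in part (D) of the code take $O(\tau)$ bits.

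\smallskip\noindent\emph{The bounds.}
A ray that ends at its limit has the length of a listed wall, or length $2^L$. Call the other rays \emph{short}. We claim that the short rays of $C'$ have only $O(1)$ distinct lengths, so that we can list these explicitly.

Trim values only decrease as the process goes on, so the length of a short ray is the value of the last trim that was applied to its row and side. Consider a connected piece, and suppose that it has short rays at five pairs (atom, side) at which it, or a piece it arose from, was trimmed in the current era. At each pair, take the class whose bucket starts just above the value of the last trim. No ray of the piece reaches this class. Extending one short ray by one column reaches it, and reaches none of the other four. So the host shatters these five classes, contradicting its tameness. Hence there are at most four such pairs.

In an era $e\ge3$ we may regard the stable piece $C$ as trimmed at all its pairs, so its short rays have at most four lengths. In an earlier era it has no short rays. The trims performed since time $t$ contribute at most four more lengths to a connected piece. Only connected pieces are trimmed, so these trims contribute at most five lengths to $C'$. This proves the claim.

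\smallskip\noindent\emph{The contexts.}
Walls of price $L$ are listed explicitly. Call the other walls \emph{cheap}. If there is a cheap wall, then $e\ge3$; let $H$ be the host of $C$ for era $e$. By Lemma \ref{lem:inv}(C), the sponsor $p$ of a cheap wall on side $\sigma$ is a row of $H$. The wall bounds a gap of a ray of $C'$, and it did not exist at time $B^{e-1}$. So in $H$, the ray $(p,\sigma,\ell^\sigma(p))$ touches a ray of $C$.

For each atom and side that has the sponsor of a cheap wall, consider the highest class of level $e-3$ that contains such a sponsor. If $C$ reaches this class, we \emph{choose} the top class of the type of $C$ at this atom and side. Otherwise we choose the class of the sponsor itself, and call it \emph{exceptional}. There are at most four exceptional classes. Indeed, adding any subset of the rays of their sponsors to the rays of $C$ gives a connected set of $H$, so $H$ shatters them.

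The host $H$ is good, so the context of the type of $C$ has price at most $\tau$. By Lemma \ref{lem:frame}(B), we can list the frames of all its classes with $O(\tau)$ bits. We list the frames of the exceptional classes explicitly. The tickets in the context of an exceptional class cover its sponsor, and they were issued before time $B^{e-1}$, so by Step 4 there are at most $\tau$ of them. Thus the contexts of the chosen classes have at most $5\tau$ tickets in total. By Step 1, the intervals of these tickets, together with the root, form a subtree of the dyadic tree. This subtree is part (A) of the code.

\smallskip\noindent\emph{The cheap walls.}
Consider a cheap wall with sponsor $p$. It was created in a main era $e'\in\{e-1,e\}$, and its price is at least the value $\delta^\sigma(p)$ at its creation. It remains to list it with $O(\delta^\sigma(p))$ bits. Let $(u,v,I)$ be the frame of the class chosen for the atom of $p$ and the side $\sigma$. By the choice of this class, $I$ is $I_{e-3}(p)$ or a higher bucket. So \eqref{eq:sand} gives
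\[
V_{e'+2}(p)\subseteq S\bigl(u,v,\min I_{e-3}(p)\bigr)\subseteq V_{e-3}(p)\subseteq V_{e'-3}(p).
\]
By Lemma \ref{lem:rep}, the object $\rep V_{e'+2}(p)$ of the wall takes $O(\delta^\sigma(p))$ bits.

The length of the wall is determined by the interval $J\supseteq I_{e'+2}(p)$ of Step 2. If $J\subseteq I$, then $I=I_{e-3}(p)$. We then list $J$ by its path from $I$, whose length is at most $\phi_{e'-3}(p)-\phi_{e'+2}(p)$.

Otherwise $\min J\le\min I$, because both intervals are dyadic and $\min J\le\ell^\sigma(p)\le\max I$. The interval $J$ was thick when the wall was created. So at that time every dyadic interval containing $J$ had a ticket whose window contains $p$. Those of these tickets that are old in era $e$ belong to the context of the chosen class, so their intervals are listed in part (A). The others have windows of level at least $e-1\ge e'-1$, so they are counted by $\delta^\sigma(p)$. Hence $J$ is reached from a listed interval by a path of length at most $\delta^\sigma(p)$.
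\end{proof}

\section{Conclusions}\label{sec:concl}

We showed that the maximum weight independent set of segments, convex polygons and other $x$-monotone polygons has a polylogarithmic approximation in polynomial time. We made no attempt to optimize the constants, which are very large.

Two limitations remain. First, we do not obtain a constant factor. Apart from the reduction to a common line, the loss $\log^{\eps}m$ arises because every bit in the name of a polygon is charged at a rate proportional to $\log\log m$, both in the cuts and in the random deletions. Second, we rely on monotonicity to define the strips, so the result does not cover arbitrary polygons. It would be interesting to remove either limitation.

\end{document}
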